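# High-rate approximate local list decoding from rank-one matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dikstein, Hopkins, Impagliazzo and Pitassi constructed the first high-rate, locally encodable, approximately locally list-decodable codes. They give two constructions on coset-complex high-dimensional expanders, one for each of two parameter regimes. We prove both of their main theorems with one elementary construction. The expansion it needs comes from two short character computations.

The parameters also improve. For every message length $N$ and every $\varepsilon$, our binary code has rate $\mathrm{poly}(\varepsilon)$ and tolerates a $\frac12-\varepsilon$ fraction of errors with list size $O(1/\varepsilon^2)$. Its local encoder and decoders have size $\mathrm{poly}(\log N,1/\varepsilon)$ and depth $O(\log^2(\log N/\varepsilon))$.

## 1. Introduction

Call a code $\mathrm{Enc}:\{0,1\}^N\to\{0,1\}^{N'}$ **$(\varepsilon,\delta,\ell)$-decodable** if some randomized algorithm, without seeing the received word, outputs oracle circuits $\mathrm{Dec}_1,\dots,\mathrm{Dec}_\ell$ with the following property. For every message $f$ and every word $w$ within relative distance $\frac12-\varepsilon$ of $\mathrm{Enc}(f)$, with probability at least $3/4$, some $\mathrm{Dec}_\nu^w$ computes $f$ on all but a $\delta$ fraction of the coordinates.

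This is approximate local list decoding, the coding form of hardness amplification [Tre]. One also wants each codeword bit to be efficiently computable from oracle access to $f$.

### Previous results

The derandomized direct product codes of [IJKW] have rate $1/\mathrm{poly}(N)$. The codes of [DHKLT] have constant rate, but their decoder is not local. The best results, and the only proofs of them that we know, are Theorems 1.1 and 1.2 of Dikstein, Hopkins, Impagliazzo and Pitassi [DHIP]. In both, $\delta$ is a small constant.

| | [DHIP, Thm 1.1] | [DHIP, Thm 1.2] | This paper |
|---|---|---|---|
| Range | $\varepsilon\le 1/\log N$ | infinitely many $N$ | all $N,\varepsilon$ |
| Rate | $\mathrm{poly}(\varepsilon)$ | $\exp(-O(\varepsilon^{-3}))$ | $\mathrm{poly}(\varepsilon)$ |
| List size | $\tilde O(\varepsilon^{-2})$ | $\tilde O(\varepsilon^{-2})$ | $O(\varepsilon^{-2})$ |
| Queries, encoding and decoding cost | $\mathrm{poly}(1/\varepsilon)$ | $(\log N)^{\exp O(\varepsilon^{-3})}$ | $\mathrm{poly}(\log N,1/\varepsilon)$ |
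| Depth | $\tilde O(\log^2\frac1\varepsilon)$ | $\mathrm{poly}(\log\log N,\exp O(\varepsilon^{-3}))$ | $O(\log^2\frac{\log N}{\varepsilon})$ |

### Our result

**Theorem 1.** *Let $N\ge2$ and $\varepsilon,\delta\in(0,\frac12]$, and put $P=(\log N)/(\varepsilon\delta)$. There is a binary linear code with message length $N$ and rate $(\varepsilon\delta)^{O(1)}$ that is $(\varepsilon,\delta,O(1/\varepsilon^2))$-decodable.*

*The decoders, and an oracle circuit computing any requested codeword bit from the message, have size $P^{O(1)}$ and depth $O(\log^2P)$. They are logspace uniform, apart from a random seed hard-wired into the decoders.*

Taking $\delta=0.01$ gives both main theorems of [DHIP], including their encoding and depth bounds. In the constant-rate regime, the dependence of the rate on $\varepsilon$ improves from exponential to polynomial, and the exponent of $\log N$ becomes an absolute constant. We do not optimize exponents. We also do not treat the other results of [DHIP], such as their lower bound or their variant with reduced encoding locality.

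### The proof in brief

We cover the message by small overlapping *views*, one for each vertex of a graph. Standard coding tools then supply a short list at each vertex, which almost always contains the true view exactly. The decoder guesses the true view at one vertex and follows matching views along edges to the target.

To keep errors from accumulating, we choose a random threshold $\tau$. We discard an edge if restricting to its overlap moves the distance between some two list elements across $\tau$. Along the remaining edges, the property "within $\tau$ of the true view" is preserved exactly. Few edges are discarded, and we route around them.

The vertices of the graph are vectors of ten truncated polynomials, and its edges apply matrices $I+tuv$ with $uv$ of rank one. This object behaves like a high-dimensional expander, but we need none of that theory.

The proof in [DHIP] uses the following, all of which are absent here:

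- the coset complexes of [KO, GV], their link structure, and expansion theorems for their inclusion and swap walks;
- canonical forms for cosets, and circuits to compute them;
- a separate three-layer system for constant rate, with its own inner direct product decoder;
- list pruning and the multiscale separation of lists.

**Credit.** Decoding by matching local lists comes from [DHKLT, DHIP]. From [DHIP] we also take four ideas: propagation along short routes, implemented as graph reachability; placing message symbols on hyperedges; randomized commutator words as routes; and routing around detectable faults. Elementary matrices over polynomial rings underlie [KO]. Random thresholds are a standard device in metric rounding, as in [CKR].

## 2. Conventions and a standard reduction

Logarithms are base 2. By rounding down, we assume that $\varepsilon$ and $\delta$ are powers of two.

A circuit is **small** if it has size $P^{O(1)}$ and depth $O(\log^2P)$, and can be constructed in space $O(\log P)$. Gates other than oracle gates have bounded fan-in. Arithmetic in a field of size $P^{O(1)}$ is done by table lookup. Thus sorting, counting, and multiplying two polynomials or two matrices of size $P^{O(1)}$ all take depth $O(\log P)$.

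**Proposition 2 (lists for almost all blocks).** *Let $B\ge1$ and $M\ge0$ be at most $P^{O(1)}$. There is a binary linear code of rate $\varepsilon^{O(1)}$ whose messages are families $(F_x)_{x\in\mathbb F_2^M}$ of $B$-bit blocks, with the following property.*

*Every word $w$ determines lists $L_x\subseteq\{0,1\}^B$ of size at most $\ell=20/\varepsilon^2$. If $w$ is within distance $\frac12-\varepsilon$ of the encoding of $(F_x)$, then*
$$\Pr_x[F_x\notin L_x]\le \frac{100M^2}{\varepsilon^4\sqrt B}.$$
*Small oracle circuits compute any codeword bit from the message, and any list $L_x$ from $w$.*

This is Reed–Solomon concatenation combined with the expander redistribution of [AEL, GI]. We prove it in Section 6.

The proposition treats the blocks as unrelated, so it leaves up to $\ell^{2^M}$ possible messages. The real problem is to choose among the lists consistently and locally. Sections 3–5 solve it.

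## 3. The graph

Fix fields $\mathbb K\subseteq\mathbb F$ of characteristic two and sizes $32\le k\le q$, and an integer $n\ge1$. Put
$$R=\mathbb F[t]/(t^{n+1}),\qquad \Omega=e_1+(tR)^{10},$$
where $e_1$ is the first standard basis vector. Then $|\Omega|=q^{10n}$. Every $10\times10$ matrix over $R$ that is congruent to $I$ modulo $t$ permutes $\Omega$.

A **move** is a matrix $s=I+tuv$, where $u\in\mathbb F^{10}$ is a nonzero column, $v\in\mathbb F^{10}$ is a nonzero row, and $vu=0$. Note that $s^2=I$. Let $S$ be the set of moves. An **edge** is a pair $(z,s)\in\Omega\times S$, and it joins $z$ and $sz$.

A **frame** is a pair $i=(U,V)$ of rank-two matrices $U\in\mathbb F^{10\times2}$ and $V\in\mathbb F^{2\times10}$ with $VU=0$. Write $u_1,u_2$ for the columns of $U$ and $v_1,v_2$ for the rows of $V$. The set $T$ of frames has size
$$|T|=(q^{10}-1)(q^{10}-q)(q^8-1)(q^8-q)\in[q^{36}/2,\;q^{36}].$$

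For a subfield $\mathbb L\subseteq\mathbb F$, define
$$H_i(\mathbb L)=\{I+tUCV:\ C\in\mathbb L^{2\times2}\}.$$
Since $VU=0$, this is a group isomorphic to $(\mathbb L^{2\times2},+)$. Its moves correspond to the matrices $C$ of rank one. A uniform such $C$ is $\xi\eta$, for a uniform nonzero column $\xi$ and a uniform nonzero row $\eta$ in $\mathbb L^2$.

The groups $H_i=H_i(\mathbb K)$ will define the code. The larger groups $G_i=H_i(\mathbb F)$ are used only for routing, so they do not affect the rate.

**Symmetry.** An element $g\in\mathrm{GL}_{10}(\mathbb F)$ acts on frames by $(U,V)\mapsto(gU,Vg^{-1})$, and on moves and groups by conjugation. The action on frames is transitive: in a suitable basis, $u_1,u_2$ are the first two basis vectors and $v_1,v_2$ are the last two coordinate functionals.

For $A,A'\in\mathrm{GL}_2(\mathbb L)$, the map
$$(U,V)\mapsto(UA,\;A'V)\tag{1}$$
permutes $T$ and leaves each group $H_i(\mathbb L)$ unchanged. After such a change of frame, any given move of $H_i(\mathbb L)$ can be written as $I+tu_1v_1$. Hence $\mathrm{GL}_{10}(\mathbb F)$ is transitive on the pairs $(H_i(\mathbb L),s)$ with $s$ a move in $H_i(\mathbb L)$. Every move occurs in such a pair. So a uniform move in the group of a uniform frame is uniform in $S$.

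**Lemma 3 (mixing).** *Choose $i\in T$ uniformly, and then a uniform move $s\in H_i(\mathbb L)$. For all $\psi:S\to[0,1]$ and $\varphi:T\to[0,1]$,*
$$\text{(a)}\ \ \mathbb E_i\big|\mathbb E[\psi(s)\mid i]-\mathbb E\psi\big|\le\frac3{\sqrt{|\mathbb L|}},\qquad \text{(b)}\ \ \mathbb E_s\big|\mathbb E[\varphi(i)\mid s]-\mathbb E\varphi\big|\le\frac3{\sqrt{|\mathbb L|}}.$$

*Proof.* (a) Put $h(u,v)=\psi(I+tuv)-\mathbb E\psi$ if $I+tuv$ is a move, and $h(u,v)=0$ otherwise. Then $|h|\le1$. Also $\sum_{u,v}h(u,v)=0$, because each move has exactly $q-1$ representations.

The variance of $\mathbb E[\psi(s)\mid i]$ equals
$$\mathbb E\big[h(U\xi,\eta V)\,h(U\xi',\eta'V)\big],$$
where $\xi,\xi',\eta,\eta'$ are independent uniform nonzero vectors in $\mathbb L^2$. Except with probability at most $2/|\mathbb L|$, both $(\xi,\xi')$ and $(\eta,\eta')$ are bases. By (1), the variance is therefore at most
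$$2/|\mathbb L|+\big|\mathbb E_i\,h(u_1,v_1)h(u_2,v_2)\big|.\tag{2}$$

To bound the last term, sum over all quadruples of vectors:
$$\Delta=\sum_{u_1,v_1,u_2,v_2}h(u_1,v_1)\,h(u_2,v_2)\,\mathbf 1[v_1u_2=v_2u_1=0].$$
Let $\chi$ be a nontrivial additive character of $\mathbb F$. The indicator equals $\mathbb E_{a,b\in\mathbb F}\,\chi(av_1u_2)\chi(bv_2u_1)$. The choice $a=b=0$ contributes $(\sum h)^2=0$.

For any other $(a,b)$, view $\chi(av_1u_2)\chi(bv_2u_1)$ as a matrix with rows $(u_1,v_1)$ and columns $(u_2,v_2)$. It is a tensor product of two $q^{10}\times q^{10}$ sign matrices. At least one of them has orthogonal rows, and hence operator norm $q^5$. The other has norm at most $q^{10}$. Thus
$$|\Delta|\le q^{15}\sum h^2\le q^{35}.$$

Every nonzero term of $\Delta$ comes from a frame, unless $u_2\in\mathbb Fu_1$ or $v_2\in\mathbb Fv_1$. There are at most $2q^{31}$ such exceptions. So the last term of (2) is at most $(q^{35}+2q^{31})/|T|\le3/q$. The variance is therefore at most $5/|\mathbb L|$, and (a) follows by Cauchy–Schwarz.

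(b) Let $\psi$ be the indicator of the moves $s$ with $\mathbb E[\varphi\mid s]>\mathbb E\varphi$. The left side of (b) equals
$$2\,\mathrm{Cov}(\varphi(i),\psi(s))=\mathbb E_i\big[(2\varphi(i)-1)\,(\mathbb E[\psi\mid i]-\mathbb E\psi)\big].$$
Now apply (a). ∎

## 4. Routing

**Proposition 4.** *There is a distribution on matrices $g$, and for each $g$ and each $x,y\in\Omega$ a sequence $W_g(x,y)$ of $O(n^3q^4)$ points of $\Omega$ that contains $x$ and $y$, such that the following hold. Let $g,x,y$ be independent, with $x$ and $y$ uniform.*

1. *Each entry of $W_g(x,y)$ is uniform in $\Omega$.*
2. *Fix any set of "bad" edges, of density $\gamma$ in $\Omega\times S$. With probability $1-O(\gamma+n^3/\sqrt q)$, some path inside $W_g(x,y)$ joins $x$ to $y$ and uses no bad edge.*
3. *If $n,q\le P^{O(1)}$, a small circuit computes $W_g(x,y)$.*

We will construct a path and thicken it into a chain of small expanders.

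### Flats and lines

A **flat** is a group $G=G_i$ together with one of its orbits $\Phi\subseteq\Omega$. Its edges are the pairs $(z,s)$ with $z\in\Phi$ and $s$ a move in $G$. Write $\gamma(\Phi)$ for the fraction of them that are bad.

The **line** of an edge $(z,s)$ is the orbit of $z$ under the group $\{I+c(s-I):c\in\mathbb F\}$. A *random line* of a flat is the line of a uniform edge of that flat. For a function $\varphi$ and a set $\Lambda$, write $\varphi(\Lambda)$ for the average of $\varphi$ over $\Lambda$.

**Lemma 5.** *Let $\Lambda$ be a random line of a flat $\Phi$.*

*(a) Every $\varphi:\Phi\to\mathbb R$ satisfies $\mathbb E\big(\varphi(\Lambda)-\varphi(\Phi)\big)^2\le\frac2q\,\mathbb E_{z\in\Phi}\,\varphi(z)^2$.*

*(b) The edges of $\Phi$ that are not bad have a connected component containing at least a $1-\gamma(\Phi)-2/q$ fraction of $\Phi$.*

*Proof.* (a) Pull $\varphi$ back to $G\cong\mathbb F^{2\times2}$ along the orbit map, and expand it in the characters $C\mapsto\chi(\mathrm{tr}(ZC))$. Averaging in direction $\xi\eta$ preserves such a character if $\eta Z\xi=0$, and kills it otherwise. For $Z\ne0$ we have $\Pr[\eta Z\xi=0]\le2/q$. Parseval's identity gives (a).

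(b) Let the components have densities $p_1\ge p_2\ge\cdots$. Choose two independent uniform points of $\Lambda$. Applying (a) to the indicator of each component, the two points lie in the same component with probability at most
$$\sum_j\big(p_j^2+2p_j/q\big)\le p_1+2/q.$$
On the other hand, we may write the points as $z$ and $(I+c(s-I))z$ with $c$ uniform. If $c=0$ they coincide. Conditioned on $c\ne0$, they are the ends of a uniform edge of the flat. So they lie in the same component with probability at least $1-\gamma(\Phi)$. ∎

### Proof of Proposition 4

**Words.** For $a\neq b$, let $e_{ab}(r)$ be the matrix that adds $r$ times coordinate $b$ to coordinate $a$. Call $e_{ab}(ct)$, with $c\in\mathbb F$, a *letter at position $(a,b)$*. We allow $c=0$. For distinct $a,b,d$ we have
$$e_{ab}(r+r')=e_{ab}(r)\,e_{ab}(r'),\qquad e_{ab}(rr')=e_{ad}(r)\,e_{db}(r')\,e_{ad}(r)\,e_{db}(r').$$
The second is the commutator identity in characteristic two.

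By repeatedly halving the exponent, we write $e_{ab}(ct^j)$ as a word of at most $4^{\lceil\log j\rceil}\le4j^2$ letters. So for $r\in tR$, the matrix $e_{ab}(r)$ is a word of at most $4n^3$ letters, *whose sequence of positions does not depend on $r$*.

**The path.** Choose $g\in\mathrm{GL}_{10}(\mathbb F)$ uniformly, conditioned on $g^{-1}e_1$ having no zero entry. This event has probability at least $1-10/q\ge1/2$. Use the columns of $g$ as a basis. In this basis, every coordinate of every point of $\Omega$ is a unit of $R$, and any two points agree modulo $t$.

Change $x$ into $y$ one coordinate at a time. For $a=1,\dots,10$, apply $e_{a,a+1}(r_a)$, with indices taken modulo 10. Here $r_a\in tR$ is the unique element that makes coordinate $a$ equal to that of $y$.

Expand these ten matrices into letters. Insert a letter with $c=0$ at the start, at the end, and between every two letters. Choose the positions of the inserted letters by a fixed rule, so that any two consecutive letters involve four distinct indices.

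There are now $m+1$ letters, with $m=O(n^3)$. Let $x_j$ be the point reached after $j$ letters, so $x_1=x$ and $x_m=y$.

For fixed $g$ and $x$, the map $y\mapsto(r_1,\dots,r_{10})$ is a bijection from $\Omega$ to $(tR)^{10}$. Hence $x$ is still uniform given $g$ and all the $r_a$. Given these data, $x_j$ is the image of $x$ under a fixed permutation. Thus *each $x_j$ is uniform given $g$*.

**Thickening.** If letter $j$ has position $(a,b)$, let $s_j$ be the move $g\,e_{ab}(t)\,g^{-1}$. Consecutive letters use disjoint indices, so the vectors defining $s_j$ and $s_{j+1}$ form a frame $i$. Let $\Gamma_j=G_i$. This group depends only on $g$, and it contains $s_j$ and $s_{j+1}$.

For $1\le j\le m$, let $\Phi_j$ be the flat $\Gamma_jx_j$. Define $W_g(x,y)$ to list all points $hx_j$ with $h\in\Gamma_j$ and $1\le j\le m$. Item 1 follows.

For item 3, computing the $r_a$ requires inverting units of $R$. This is done with the identity $(1-r)^{-1}=\prod_{0\le j\le\log n}(1+r^{2^j})$, valid for $r\in tR$. All the $x_j$ are then computed in parallel, by balanced trees of matrix products. Each stage has depth $O(\log^2P)$.

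**Avoiding bad edges.** For $j<m$, the edges $(x_j,s_{j+1})$ and $(x_{j+1},s_{j+1})$ have the same line. Call it $\Lambda_j$. It lies in both $\Phi_j$ and $\Phi_{j+1}$.

Consider the *reference experiment*: choose a uniform frame $i$, a uniform $z\in\Omega$, and a uniform move $s\in G_i$. Given the resulting flat $G_iz$, the pair $(z,s)$ is a uniform edge of it.

If $g$ were uniform in $\mathrm{GL}_{10}(\mathbb F)$, then by transitivity $(\Gamma_j,s_j)$ and $(\Gamma_j,s_{j+1})$ would each be distributed as $(G_i,s)$. Our conditioning on $g$ at most doubles probabilities, and $x_j$ is uniform given $g$. This gives the following fact.

> **(∗)** The expectation of a nonnegative function of $(\Gamma_j,x_j,s_j)$, or of $(\Gamma_j,x_j,s_{j+1})$, is at most twice its expectation in the reference experiment.

Let $\beta(z)=\Pr_{s\in S}[(z,s)\text{ is bad}]$. Apply Lemma 3(a) with $\mathbb L=\mathbb F$ at each point $z$, average over the flat, and use (∗). This gives
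$$\mathbb E\,|\gamma(\Phi_j)-\beta(\Phi_j)|\le6/\sqrt q.$$
By Lemma 5(a) and (∗), each of $\beta(\Phi_j)$ and $\beta(\Phi_{j+1})$ differs from $\beta(\Lambda_j)$ by at most $3/\sqrt q$ in expectation. Hence
$$\mathbb E\,|\gamma(\Phi_{j+1})-\gamma(\Phi_j)|\le18/\sqrt q.$$
Also $\mathbb E\,\gamma(\Phi_1)\le2\gamma$ by (∗). Therefore
$$\mathbb E\,\max_j\gamma(\Phi_j)\le2\gamma+18m/\sqrt q.\tag{3}$$
The term $\gamma$ is not multiplied by the path length. This is what will give constant rate.

For every flat, fix in advance a largest component of its non-bad edges. Let $K_j$ be the one for $\Phi_j$. Consider three events.

- Some $\gamma(\Phi_j)$ exceeds $1/8$. By (3) and Markov's inequality, this has probability $O(\gamma+m/\sqrt q)$.
- For some $j$, the density of $K_j$ or of $K_{j+1}$ in $\Lambda_j$ differs by at least $1/4$ from its density in its own flat. By Lemma 5(a), Chebyshev's inequality and (∗), this has probability $O(m/q)$.
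- Either $x\notin K_1$ or $y\notin K_m$. By Lemma 5(b) and (∗), this has probability $O(\gamma+1/q)$.

Suppose that none of them occurs. By Lemma 5(b), every $K_j$ has density at least $3/4$ in $\Phi_j$. So $K_j$ and $K_{j+1}$ each contain more than half of $\Lambda_j$, and they intersect. The chain $K_1,\dots,K_m$ then connects $x$ to $y$, which proves item 2. ∎

## 5. Proof of Theorem 1

**Parameters.** Let $k=c_0\,\varepsilon^{-8}\delta^{-4}$, where the constant $c_0$ is a sufficiently large power of two. Let $q$ be the least power of $k$ with $q\ge k\log^6N$. Then $q\le P^{O(1)}$.

If $N<|T|q^{10}$, use Proposition 2 with a single block, taking $M=0$ and $B=N$. The list then always contains the whole message, and we are done.

Otherwise, let $n\ge1$ be maximal with $|T|q^{10n}\le N$. Then $n\le\log N$. Put $b=\lceil N/(|T||\Omega|)\rceil\le q^{10}$. Pad the message with zeros to $b|T||\Omega|\le2N$ bits, and regard it as a function
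$$f:T\times\Omega\to\{0,1\}^b.$$
To decompose a message index, use its low-order bits for the point of $\Omega$. The remaining $O(\log P)$ bits give the frame and the offset by table lookup.

**The code.** A **view** is a family $A=(A_i)_{i\in T}$ of functions $A_i:H_i\to\{0,1\}^b$. It consists of $B=bk^4|T|$ bits. The **true view** at $z\in\Omega$ is
$$(F_z)_i(h)=f(i,hz).$$
Identify $\Omega$ with $\mathbb F_2^M$, where $M\le\log N$. Encode the family $(F_z)_{z\in\Omega}$ using Proposition 2.

This code is linear, and a small circuit computes any of its bits. The views have total length at most $2k^4N$, so the rate is $\varepsilon^{O(1)}/k^4=(\varepsilon\delta)^{O(1)}$.

**Matching views.** For a move $s$, let $T_s=\{i:s\in H_i\}$. Define two distances between views:
$$d(A,A')=\Pr_{i\in T}[A_i\ne A'_i],\qquad d_s(A,A')=\Pr_{i\in T_s}[A_i\ne A'_i].$$
In Lemma 3 with $\mathbb L=\mathbb K$, the frame $i$ is uniform in $T_s$ given $s$. So part (b) of that lemma says that, for any two views,
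$$\mathbb E_s\,|d_s(A,A')-d(A,A')|\le3/\sqrt k.\tag{4}$$

Say that $A$ and $A'$ **match along $s$** if $A'_i(h)=A_i(hs)$ for all $i\in T_s$ and $h\in H_i$. The true views $F_z$ and $F_{sz}$ match along $s$. Since $h\mapsto hs$ permutes $H_i$, it follows that
$$A,A'\text{ match along }s\quad\Longrightarrow\quad d_s(A,F_z)=d_s(A',F_{sz}).\tag{5}$$

**Bad edges.** Fix $w$ within distance $\frac12-\varepsilon$ of $\mathrm{Enc}(f)$, and let $L_z$ be its lists. Choose a threshold $\tau$ uniformly from $\{j\delta/(4k):0\le j<k\}$. Say that a move $s$ is **faithful at $z$** if
$$d(A,A')\le\tau\iff d_s(A,A')\le\tau\qquad\text{for all }A,A'\in L_z.$$
An edge $(z,s)$ is **good** if $s$ is faithful at both $z$ and $sz$, and **bad** otherwise. This can be checked from the two lists, without knowing $f$.

Fix a pair $A,A'$ and a move $s$. The equivalence fails with probability at most $4|d(A,A')-d_s(A,A')|/\delta+1/k$ over $\tau$. Average over $s$ using (4), and sum over the at most $\binom\ell2$ pairs at each end of the edge. The density $\gamma_\tau$ of bad edges therefore satisfies
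$$\mathbb E_\tau\,\gamma_\tau\le\ell^2\Big(\frac{12}{\delta\sqrt k}+\frac1k\Big)=O\big(\delta/\sqrt{c_0}\big).\tag{6}$$

**The decoder.** The seed consists of $\tau$, the matrix $g$ of Proposition 4, and a uniform $x\in\Omega$, all independent. For $\nu=1,\dots,\ell$, the circuit $\mathrm{Dec}_\nu$ answers a request for a bit of $f(i,y)$ as follows.

1. Compute $W=W_g(x,y)$ and the lists $L_z$ for all $z\in W$.
2. Form a graph on the pairs $(z,A)$ with $z\in W$ and $A\in L_z$. Link $(z,A)$ to $(sz,A')$ whenever $(z,s)$ is good and $A,A'$ match along $s$.
3. Start from $x$ and the $\nu$-th element of $L_x$. Find the first $A\in L_y$ such that $(y,A)$ is reachable, and output the requested bit of $A_i(I)$. If the starting element or such an $A$ does not exist, output 0.

The graph has $P^{O(1)}$ vertices, and there are at most $q^{20}$ moves. All links can therefore be tested in parallel. Reachability is computed by repeatedly squaring the adjacency matrix. So the circuit is small.

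**Correctness.** Call $(\tau,g,x,y)$ *successful* if

- $F_z\in L_z$ for all $z\in W$, and
- a path of good edges inside $W$ joins $x$ to $y$.

By Proposition 2, Proposition 4(1) and a union bound, the first condition fails with probability
$$O\!\left(\frac{n^3q^4M^2}{\varepsilon^4\sqrt B}\right)=O(1/q).$$
Here we used $\sqrt B\ge q^{18}$ and $n^3M^2/\varepsilon^4\le q$.

The bad edges depend only on $w$ and $\tau$, and $n^3/\sqrt q\le1/\sqrt k$. So by Proposition 4(2) and (6), the second condition fails with probability $O(\delta/\sqrt{c_0})$.

To sample $g$ with fair coins, draw a uniform matrix, and count it as a failure if it is singular or $g^{-1}e_1$ has a zero entry. This adds $O(1/q)$. For large $c_0$, the total failure probability is at most $\delta/16$.

Suppose the tuple is successful. Let $\nu$ be the position of $F_x$ in $L_x$, which does not depend on $y$. True views match along every edge, so $(y,F_y)$ is reachable from $(x,F_x)$. Hence step 3 finds some $A$.

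Now consider any link from $(z,A')$ to $(sz,A'')$. Both true views are in their lists, so faithfulness and (5) give
$$d(A',F_z)\le\tau\iff d_s(A',F_z)\le\tau\iff d_s(A'',F_{sz})\le\tau\iff d(A'',F_{sz})\le\tau.$$
The starting view has distance 0 from the truth. Thus every reachable view is within $\tau$ of the corresponding true view, and in particular $d(A,F_y)\le\delta/4$.

The choice of $A$ does not depend on $i$. So $A_i(I)=f(i,y)$ for all but a $\delta/4$ fraction of the frames $i$.

By Markov's inequality, with probability at least $3/4$ over the seed, at most a $\delta/4$ fraction of the points $y$ are unsuccessful. In that case $\mathrm{Dec}_\nu$ errs on at most a $\delta/2$ fraction of the padded message. This is at most $\delta N$ bits. ∎

## 6. Proof of Proposition 2

This section assembles known techniques [AEL, GI, GS, Sud]. It uses three classical facts, which are the only external results in the paper. The *correlation* of two binary words is their normalized inner product as $\pm1$ vectors.

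- **(F1)** [AGHP] If $D$ is a power of 4, there is a sequence of $D$ vectors in $\mathbb F_2^M$ on which every nontrivial character has average at most $M/\sqrt D$ in absolute value. It is computable in space $O(\log(D+M))$.
- **(F2)** [NN] For $b\ge1$ and $0<\lambda\le\frac12$, there is a binary linear code of dimension $b$ and length $b\lambda^{-O(1)}$ whose distinct codewords have correlation at most $\lambda$ in absolute value. It is computable in space $O(b+\log\frac1\lambda)$. Its bits are sums of bits of a good code, taken along short expander walks.
- **(F3)** [BGH, Mul] A nonzero solution of a homogeneous linear system over $\mathbb F_2$, if one exists, can be found in logspace-uniform $\mathrm{NC}^2$.

### Weighted Reed–Solomon decoding

Put $\alpha=\varepsilon^2/10$. Given a length $B$, let $D$ be the least power of 4 such that $r=\lfloor\alpha^3D/32\rfloor$ satisfies $r\log D\ge B$. Then
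$$D\ge\sqrt B\qquad\text{and}\qquad D\log D\le B\,\varepsilon^{-O(1)}.$$
Embed the $B$-bit strings $\mathbb F_2$-linearly into the polynomials of degree less than $r$ over $\mathbb F_D$. The *Reed–Solomon encoding* of a string is the table of values of its polynomial.

A **weighting** is a function $\omega:\mathbb F_D^2\to[0,1]$ with $\sum_c\omega(a,c)\le1$ for each $a$. The weight of a polynomial $p$ is $\mathbb E_a\,\omega(a,p(a))$. Call $p$ **heavy** if it has degree less than $r$ and weight at least $\alpha$. In each use below, $D\le P^{O(1)}$ and the weights have a common denominator of size $P^{O(1)}$.

**Lemma 6.** *The heavy polynomials have total weight at most 2, and a small circuit lists them.*

*Proof.* Take any $h\le3/\alpha$ distinct heavy polynomials. At each point $a$, the sum of their values $\omega(a,p(a))$ is at most 1 plus the number of pairs that agree at $a$. Their total weight is therefore at most $1+\binom h2r/D\le2$, which forces $h\le2/\alpha$. Since $\lfloor2/\alpha\rfloor+1\le3/\alpha$, there are at most $2/\alpha$ heavy polynomials in all, and the weight bound applies to all of them together.

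To list them, we use Sudan's algorithm [Sud] with Newton iteration (see also [CHK]). Let $Z=\{(a,c):\omega(a,c)\ge\alpha/2\}$. Then $|Z|\le2D/\alpha$, and the graph of each heavy polynomial meets $Z$ in at least $\alpha D/2$ points.

Consider the monomials $X^iY^j$ with $i<\alpha D/4$ and $j\le\alpha D/(4r)$. There are more than $\alpha^2D^2/(16r)\ge|Z|$ of them, so some nonzero combination $Q$ vanishes on $Z$. Choose one of least $Y$-degree. This is done with (F3), trying all bounds on the $Y$-degree in parallel.

Let $p$ be heavy. Then $Q(X,p(X))$ has degree less than $\alpha D/2$ and at least $\alpha D/2$ roots, so it is zero. Write $Q=(Y-p)Q_1$. If $Y-p$ divided $Q_1$, then $Q_1$ would also vanish on $Z$, contradicting minimality. Hence $\partial_YQ(X,p(X))=Q_1(X,p(X))$ is a nonzero polynomial of degree less than $D$. It is therefore nonzero at some $a\in\mathbb F_D$.

Start from $z=p(a)$ and $u=1/\partial_YQ(a,p(a))$. Repeat the following two updates, in order, modulo $(X-a)^r$:
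$$z\leftarrow z-u\,Q(X,z),\qquad u\leftarrow u\,\big(2-u\,\partial_YQ(X,z)\big).$$
Each round doubles the power of $X-a$, up to $r$, modulo which $z\equiv p$ and $u\,\partial_YQ(X,p)\equiv1$. So $z=p$ after $\lceil\log r\rceil$ rounds.

Each round has depth $O(\log P)$. Indeed, $Q(X,z)$ and $\partial_YQ(X,z)$ have degree less than $D$, so they can be computed by evaluation and interpolation. Run the iteration from all $D^2$ guesses for $(a,p(a))$ in parallel. Keep the heavy outputs, sort them, and remove duplicates. ∎

### The encoding

Let $p_x$ be the polynomial of the block $F_x$, and let $(\sigma_a)_{a\in\mathbb F_D}$ be the vectors from (F1). For $y\in\mathbb F_2^M$, form the **bundle**
$$\big(p_{y+\sigma_a}(a)\big)_{a\in\mathbb F_D}.$$
Thus $p_x(a)$ is entry $a$ of the bundle at $x+\sigma_a$.

Treat each bundle as a string of $D\log D$ bits, and apply the Reed–Solomon encoding for that length. Then encode each resulting symbol with the code of (F2), taking $\lambda=\varepsilon^2/2$.

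Each of the three encodings is linear and has rate $\varepsilon^{O(1)}$. A codeword bit depends on only $D$ blocks, and a small circuit computes it.

### The lists

We pass weights back through the three encodings.

**Symbols.** Consider one received word of the innermost code. If a codeword has correlation $\rho\ge\varepsilon$ with it, give the corresponding symbol weight $\rho^2/2$. Give all other symbols weight 0.

These weights sum to at most 1. To see this, let $c_j$ be the codewords with correlations $\rho_j\ge\varepsilon$, and put $J=\sum\rho_j^2$. The inner product of the received word with $\sum\rho_jc_j$ is $J$. By Cauchy–Schwarz,
$$J^2\le\Big\|\sum\rho_jc_j\Big\|^2\le J+\frac{\varepsilon^2}2\Big(\sum\rho_j\Big)^2\le J+\frac{J^2}2.$$
Hence $J\le2$.

The correlation $\rho$ of the true symbol has average at least $2\varepsilon$ over all positions. Thus $\rho\,\mathbf 1[\rho\ge\varepsilon]$ has average at least $\varepsilon$. By convexity, the true symbols have average weight at least $\varepsilon^2/2=5\alpha$.

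**Bundles.** For each $y$, apply Lemma 6 to these symbol weights. Give each bundle whose polynomial is heavy half the weight of that polynomial. Give all other bundles weight 0. The weights at $y$ again sum to at most 1.

Let $\theta(y)$ be the weight of the true bundle at $y$. Then $\mathbb E\,\theta\ge(5\alpha-\alpha)/2=2\alpha$.

**Blocks.** Let $\omega_x(a,c)$ be the total weight of the bundles at $x+\sigma_a$ whose entry $a$ equals $c$. This is a weighting. Let $L_x$ consist of the $B$-bit strings whose polynomials are heavy for $\omega_x$. By Lemma 6, $|L_x|\le2/\alpha=20/\varepsilon^2$.

Computing $L_x$ reads only $D$ encoded bundles. It takes an exhaustive search over the $P^{O(1)}$ innermost codewords, followed by two layers of the circuit of Lemma 6. So it is done by a small circuit.

The true polynomial $p_x$ has weight at least $\mathbb E_a\,\theta(x+\sigma_a)$. As a function of $x$, this average has mean at least $2\alpha$. By (F1) and Parseval's identity, its variance is at most $M^2/D$. Chebyshev's inequality now gives
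$$\Pr_x[F_x\notin L_x]\le\frac{M^2}{\alpha^2D}\le\frac{100M^2}{\varepsilon^4\sqrt B}.\qquad∎$$

## References

- **[AEL]** N. Alon, J. Edmonds, M. Luby. Linear time erasure codes with nearly optimal recovery. FOCS 1995.
- **[AGHP]** N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures & Algorithms*, 1992.
- **[BGH]** A. Borodin, J. von zur Gathen, J. Hopcroft. Fast parallel matrix and GCD computations. *Information and Control*, 1982.
- **[CHK]** S. Chatterjee, P. Harsha, M. Kumar. Deterministic list decoding of Reed–Solomon codes. arXiv:2511.05176.
- **[CKR]** G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. SODA 2001.
- **[DHIP]** Y. Dikstein, M. Hopkins, R. Impagliazzo, T. Pitassi. High rate efficient local list decoding from HDX. arXiv:2601.22535.
- **[DHKLT]** I. Dinur, P. Harsha, T. Kaufman, I. Livni Navon, A. Ta-Shma. List decoding with double samplers. SODA 2019; arXiv:1808.00425.
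- **[GI]** V. Guruswami, P. Indyk. Expander-based constructions of efficiently decodable codes. FOCS 2001.
- **[GS]** V. Guruswami, M. Sudan. List decoding algorithms for certain concatenated codes. STOC 2000.
- **[GV]** L. Grave de Peralta, I. Valentiner-Branth. High-dimensional expanders from Kac–Moody–Steinberg groups. *European Journal of Combinatorics*, 2025.
- **[IJKW]** R. Impagliazzo, R. Jaiswal, V. Kabanets, A. Wigderson. Uniform direct product theorems: simplified, optimized, and derandomized. *SIAM Journal on Computing*, 2010.
- **[KO]** T. Kaufman, I. Oppenheim. Construction of new local spectral high dimensional expanders. STOC 2018.
- **[Mul]** K. Mulmuley. A fast parallel algorithm to compute the rank of a matrix over an arbitrary field. *Combinatorica*, 1987.
- **[NN]** J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. *SIAM Journal on Computing*, 1993.
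- **[Sud]** M. Sudan. Decoding of Reed–Solomon codes beyond the error-correction bound. *Journal of Complexity*, 1997.
- **[Tre]** L. Trevisan. List-decoding using the XOR lemma. FOCS 2003.
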